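\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\area}{\operatorname{area}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Mean convex translators]{Universality of Mean Convex Translators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E10, 53A10, 53C42}
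\keywords{Mean curvature flow, translators, arrival time, minimal hypersurfaces, catenoids.}

\begin{abstract}
For $n\ge 3$, we show that the mean curvature flow of any closed mean convex hypersurface in $\RR^n$, singularities included, is a limit of rescaled horizontal slices of complete, properly immersed translators in $\RR^{n+1}$ with positive mean curvature. Along the way, we approximate any such hypersurface by the compact cores of complete minimal hypersurfaces with catenoidal ends.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A hypersurface $M$ in $\RR^{n+1}$ is called a {\bf translator} if mean curvature flow moves it straight down with unit speed, that is, if
\[
   \overrightarrow{H}=-\ee_{n+1}^\perp .
\]
A translator with positive mean curvature is locally the graph of a function $u$ such that
\begin{equation}\label{translator-equation}
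  \Qq u:=-\Div\left(\frac{Du}{\sqrt{1+|Du|^2}}\right)-\frac1{\sqrt{1+|Du|^2}}=0 .
\end{equation}
Solutions of~\eqref{translator-equation} will also be called translators.

In $\RR^3$ there are very few complete translators with positive mean curvature. Spruck and Xiao~\cite{SX} proved that they are convex, and Hoffman, Ilmanen, Mart\'in and White~\cite{HIMW} finished their classification: they are the grim reaper surfaces (tilted or not), the $\Delta$-wings, and the bowl soliton. Here we show that in every higher dimension the situation is the opposite. Every closed mean convex flow can be seen, with any desired accuracy, inside such a translator.

To state the result, let $N\subset\RR^n$ be a smooth, closed, connected, embedded hypersurface with positive mean curvature, and let $D$ be the open region it bounds. The level set flow of $N$ sweeps out $D$. It is described by the {\bf arrival time} $U:\overline D\to[0,\infty)$, whose level set $\{U=t\}$ is the flow at time $t$. The function $U$ is the viscosity solution of
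\[
   -|DU|\,\Div\left(\frac{DU}{|DU|}\right)=1,\qquad U|_N=0 .
\]
Elliptic regularization~\cite{ES1,I} approximates $U$ by translators with boundary. Our main theorem says that one can use complete translators instead.

\begin{theorem}\label{main-theorem}
Let $n\ge3$, and let $N$, $D$ and $U$ be as above. There exist numbers $R_j\to\infty$ and complete, connected, properly immersed translators $M_j$ in $\RR^{n+1}$ with the following properties:
\begin{enumerate}[\upshape(1)]
\item\label{main-1} $M_j$ has positive mean curvature and finite entropy.
\item\label{main-2} $M_j$ contains the graph of a function $u_j$ such that
\[
   U_j(x):=R_j^{-2}\,u_j(R_jx)
\]
is defined on any given compact subset of $D$ for large $j$, and converges uniformly on that subset to $U$.
\item\label{main-3} Near each point of $D$ where $U$ is smooth and $DU\ne0$, the level sets of $U_j$ converge smoothly, with multiplicity one, to the level sets of $U$.
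\item\label{main-4} $M_j$ has a retract diffeomorphic to $\overline D$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{slice-corollary}
Let $n\ge 3$. Every closed, connected, embedded hypersurface in $\RR^n$ with nonnegative mean curvature is a smooth limit of dilated components of horizontal slices of complete translators in $\RR^{n+1}$ with positive mean curvature.
\end{corollary}

\begin{corollary}\label{topology-corollary}
Let $n\ge3$. Every closed, connected submanifold of $\RR^n$ of codimension at least two is homeomorphic to a retract of a complete translator in $\RR^{n+1}$ with positive mean curvature.
\end{corollary}

Thus a scale-invariant local inequality that holds on all complete translators in $\RR^{n+1}$ with positive mean curvature must also hold on the product of $\RR$ with every closed mean convex flow in $\RR^n$. This rules out convexity, curvature pinching, and Hamilton's Harnack inequality. For $n=2$ the theorem is false. There the $u_j$ are concave, whereas the arrival time of a convex curve need not be.

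Let us compare this with what is known in higher dimensions. Convex translators that are not rotationally symmetric were found by X.-J.~Wang~\cite{Wang}, and families of translating graphs were constructed in~\cite{HIMW}. The noncollapsed translators were classified by Choi, Haslhofer and Hershkovits~\cite{CHH} in $\RR^4$ and by Bamler and Lai~\cite{BL} in all dimensions. Two-convex translators are convex~\cite{SS,XY}. Chow and Zhu~\cite{CZ} proved that entire translating graphs are convex if $n\le7$, and D\'avila, del Pino and Wei~\cite{DPW} constructed a one-parameter family of nonconvex entire ones for each $n\ge8$. The rigidity theorems in this list all assume more than $H>0$. Theorem~\ref{main-theorem} shows that, from $\RR^4$ on, completeness and $H>0$ place no restriction on which closed mean convex flows appear at large scales.

The proof has two parts:
\begin{enumerate}
\item We balance the mean curvature of $N$ by the pull of many tiny catenoidal necks, each of which opens into an end of its own. The result (Theorem~\ref{many-ends-theorem}) is a complete minimal hypersurface $\Sigma$ that bounds an immersed region $X$, consisting of a near copy of $D$ and one unbounded piece for each neck.
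\item We construct a complete translator over a subdomain of $X$ that tends to $-\infty$ along $\Sigma$. Its slices leave $\Sigma$ because the necks are unstable. We show that they close all of the necks before they have moved appreciably into $D$ (Propositions~\ref{barrier-proposition} and~\ref{closing-proposition}).
\end{enumerate}

Both parts build on earlier ideas. Fakhi and Pacard~\cite{FP} added an end to a minimal hypersurface by attaching half of a small catenoid, and Section~\ref{ends-section} is a variant of their local analysis. Many small necks are used to balance mean curvature in doubling constructions such as~\cite{KY}. Ancient flows that leave an unstable minimal hypersurface were constructed by Choi and Mantoulidis~\cite{CM}, Mramor and Payne~\cite{MP}, Han~\cite{Han}, and Choi, Huang and Lee~\cite{CHL}. Our barriers are modeled on the classical ones for Fisher--KPP traveling fronts.

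We point out one limitation. The ends of $\Sigma$ cross each other, so the $M_j$ are graphs over flat manifolds immersed in $\RR^n$, not over subsets of $\RR^n$. We do not know whether Theorem~\ref{main-theorem} holds with embedded translators.

\section{Preliminaries}

Throughout, $n\ge3$ and $m=n-1$. The boundary of a region is oriented by its outward unit normal $\nu$, and its mean curvature $H$ is positive if the region is a ball. With this convention, $\Qq u=H-\langle\nu,\ee_{n+1}\rangle$ on the boundary of the region below the graph of $u$. We call $u$ a {\bf supersolution} if $\Qq u\ge0$ and a {\bf subsolution} if $\Qq u\le 0$.

By a {\bf flat manifold} we mean an $n$-manifold $X$, possibly with boundary, together with an immersion $\iota:X\to\RR^n$ and the induced metric. Equation~\eqref{translator-equation} makes sense on $X$.

The difference of two translators satisfies the strong maximum principle. The Dirichlet problem for~\eqref{translator-equation} on a ball is solvable for all continuous data, and bounded families of translators satisfy interior estimates of every order; see~\cite{GT} and, for the gradient estimate, \cite[Theorem~5.2]{ES3}. Hence Perron's method applies:

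\begin{theorem}\label{perron-theorem}
Let $v^-\le v^+$ be real-valued functions on a flat manifold without boundary. Suppose that $v^-$ is a $C^{1,1}_{\rm loc}$ subsolution and that $v^+$ is locally the minimum of finitely many smooth supersolutions. Then there is a smooth translator $u$ with $v^-\le u\le v^+$.
\end{theorem}

\begin{theorem}\label{compactness-theorem}
Let $u_j$ be translators on open sets that exhaust a flat manifold $O$ without boundary. If the $u_j$ are locally uniformly bounded below, then a subsequence converges to a continuous function $u:O\to(-\infty,\infty]$. The convergence is smooth on $\{u<\infty\}$.
\end{theorem}

\begin{proof}
Let $B\subset\subset O$ be a ball. By~\cite[Theorem~12.1]{HIMW}, a subsequence of the graphs converges in $B\times\RR$ to a closed set, each of whose components is either a vertical cylinder or a smooth graph over an open subset of $B$. Convergence to components of the second kind is smooth. The lower bound excludes components of the first kind. Over the points of $B$ not covered by the limit set, $u_j\to\infty$, and the limit function is continuous because the limit set is closed. Now take a diagonal subsequence.
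\end{proof}

We need the following form of elliptic regularization, due to Evans and Spruck~\cite[\S7]{ES1}.

\begin{theorem}\label{regularization-theorem}
Let $D$ and $U$ be as in the introduction. For all large $R$ there is a translator $v_R\ge0$ on $RD$ with boundary values $0$, and $R^{-2}v_R(Rx)\to U(x)$ uniformly on $\overline D$ as $R\to\infty$.
\end{theorem}

For small $\delta$ of either sign, let $D_\delta$ be the region bounded by the hypersurface parallel to $N$ at signed outward distance $\delta$. Its boundary has positive mean curvature. For $\delta>0$, the flow of $\partial D_\delta$ enters $D$, and the flow of $N$ enters $D_{-\delta}$, within time $O(\delta)$. By the comparison principle,
\begin{equation}\label{parallel-domains}
  \text{the arrival times of $D_{\pm\delta}$ differ from $U$ by $O(\delta)$ on $D_{-\delta}$.}
\end{equation}

Given a sequence of functions $u_j$, we define its {\bf blow-up set} to be the set of limits of sequences $x_j$ along which $u_j(x_j)$ is unbounded above. It is closed. The next lemma is an elementary analog of White's maximum principle for area blow-up sets~\cite{W2}.

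\begin{lemma}\label{blow-up-lemma}
Let $Z$ be the blow-up set of a sequence of translators defined on an open subset of $\RR^n$. Suppose that near a point $x$ of that subset, $Z$ lies in a closed region whose boundary is smooth, contains $x$, and has positive mean curvature. Then $x\notin Z$.
\end{lemma}

\begin{proof}
Add $|\cdot-x|^4$ to the signed distance from the boundary. This gives a smooth function $f$ on a small closed ball $B$ about $x$ such that $f(x)=0$, $Df\ne0$, $f>0$ on $Z\cap\partial B$, and the regions $\{f\ge t\}$ have mean curvature at least $c>0$. Choose $\delta>0$ so that $f>\delta$ on $Z\cap\partial B$. Then the translators $u_j$ are bounded above by a constant $C$ on $\partial B\cap\{f\le\delta\}$. Let
\[
   v=C+\frac{\Lambda}{\delta-f}\qquad\text{on $B\cap\{f<\delta\}$}.
\]
Since $|Dv|^{-1}=O(\Lambda^{-1})$ and $|D^2v|\,|Dv|^{-3}=O(\Lambda^{-2})$ uniformly, $\Qq v$ differs from the mean curvature of the level sets of $f$ by $O(\Lambda^{-1})$. Thus $v$ is a supersolution for large $\Lambda$. By the maximum principle $u_j\le v$, so the $u_j$ are bounded above near $x$.
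\end{proof}

\section{Catenoidal Ends with Prescribed Boundary}\label{ends-section}

We write points of $\RR^n$ as $(y,h)\in\RR^m\times\RR$ and set $r=|y|$. The unit catenoid is
\[
   \Cc=\{r\ge1,\ |h|=g(r)\},\qquad g(1)=0,\quad g'(r)=(r^{2m-2}-1)^{-1/2}.
\]
It bounds the {\bf solid catenoid} $K$, the closed region that contains the $h$-axis. Let $G(r)$ be the function with $G(1)=0$ and $G'=-r^{1-m}$. On the annulus
\[
   \mathcal A=\{y\in\RR^m:1/2\le|y|\le1\},
\]
the lower end of $b\,\Cc$ is, up to vertical translation, the graph of $b^{m-1}G+O(b^{2m-2})$.

Fix the H\"older exponent $\theta=1/(8m)$. Multiplying the metric of $\Cc$ by $r^{-2}$ gives the product metric on $\RR\times\Sph^{m-1}$. For a positive function $\varpi$, let $\|v\|_{k,\varpi}$ be the supremum over $x$ of $\varpi(x)^{-1}$ times the $C^{k,\theta}$ norm of $v$ on the unit ball about $x$ in the product metric. We use the weight $r$ and the weight
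\[
   \varpi=\begin{cases} r^{3/2}&\text{on the lower half of $\Cc$},\\ r^{1/2-m}&\text{on the upper half of $\Cc$}.\end{cases}
\]

Fix a smooth, rotationally invariant vector field $Y$ along $\Cc$ such that $\langle Y,\nu\rangle>0$ and such that, for $r\ge2$, $Y=\ee_n$ on the lower end and $Y=-\ee_n$ on the upper end. The {\bf $Y$-graph} of $v$ is the hypersurface $x\mapsto x+v(x)Y(x)$. Let $\Cc_b$ be the union of the upper half of $\Cc$ and the part of the lower half where $r\le1/b$. If $f$ is a function on $\Sph^{m-1}$, we let $\hat f$ be its harmonic extension to the unit ball.

\begin{proposition}\label{end-proposition}
Let $b>0$ and $\kappa>0$ be sufficiently small, and suppose that $\|f\|_{C^{2,\theta}(\Sph^{m-1})}\le\kappa$. Then the graph of $f$ bounds an immersed minimal hypersurface $\Gamma(b,f)$ with the following properties:
\begin{enumerate}[\upshape(1)]
\item\label{end-1} Up to vertical translation, $b^{-1}\Gamma(b,f)$ is the $Y$-graph of a function $v$ on $\Cc_b$ with $\|v\|_{2,r}\le C\kappa$.
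\item\label{end-2} Over $\mathcal A$, the lower end of $\Gamma(b,f)$ is the graph of a function $\ell$ such that
\[
   \|\ell-\hat f-b^{m-1}G\|_{C^{2,\theta}(\mathcal A)}\le C(\kappa^2+\kappa b^{1/2}+b^{2m-2}).
\]
\item\label{end-3} The map $(b,f)\mapsto\ell$ is $O(m)$-equivariant, and it is continuous with respect to the $C^2$ topologies.
\end{enumerate}
Here $C$ depends only on $n$.
\end{proposition}

\begin{proof}
Let $\Mm(v)$ be $r^2$ times the mean curvature of the $Y$-graph of $v$, and let $\Ll=D\Mm(0)$. Where $r\ge2$, $\Mm$ is given by the minimal surface operator for graphs. By scaling, it follows that
\begin{equation}\label{lipschitz}
   \|(D\Mm(v)-D\Mm(v'))\xi\|_{0,\varpi}\le C\|v-v'\|_{2,r}\|\xi\|_{2,\varpi}
\end{equation}
whenever $\|v\|_{2,r}$ and $\|v'\|_{2,r}$ are small.

For small $\tau\in\RR^m$, rotate $\Cc$ about the origin so that its axis is normal to the plane $h=\tau\cdot y$. The result is the $Y$-graph of a function $v_\tau$, and
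\[
  \Mm(v_\tau)=0,\qquad v_0=0,\qquad \|\partial_\tau v_\tau\|_{2,r}\le C .
\]
On the lower end, $\partial_\tau(v_\tau-\tau\cdot y)$ and its scale-invariant derivatives are $O(\log r)$, because $g(r)=O(\log r)$. Therefore
\begin{equation}\label{tilt}
   \left\|\partial_\tau\big(b\,v_\tau(y/b)-\tau\cdot y\big)\right\|_{C^{2,\theta}(\mathcal A)}\le Cb^{1/2}.
\end{equation}
(Functions on the lower end are regarded as functions of $y$.)

We look for a function $\xi$ on $\Cc_b$, a vector $\tau$, and a constant $c$ such that
\begin{equation}\label{end-system}
   \Mm(v_\tau+\xi)=0,\qquad c+b\,(v_\tau+\xi)(\omega/b)=f(\omega)\quad(\omega\in\Sph^{m-1}).
\end{equation}
Give triples $(\xi,\tau,c)$ the norm $b^{-1/2}\|\xi\|_{2,\varpi}+|\tau|+|c|$, and give pairs $(F,f)$ the norm $b^{-1/2}\|F\|_{0,\varpi}+\|f\|_{C^{2,\theta}}$. By Theorem~\ref{linear-theorem} below, the linear map
\begin{equation}\label{linear-map}
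   \Ll_b(\xi,\tau,c)=\big(\Ll\xi,\ c+\tau\cdot\omega+b\,\xi(\omega/b)\big)
\end{equation}
is an isomorphism whose inverse has norm at most $C_1$, independent of $b$.

Note that $\|\xi\|_{2,r}\le b^{-1/2}\|\xi\|_{2,\varpi}$ on $\Cc_b$, and that
\[
   \Mm(v_\tau+\xi)-\Ll\xi=\int_0^1\big(D\Mm(v_\tau+t\xi)-D\Mm(0)\big)\xi\,dt .
\]
Thus by~\eqref{lipschitz} and~\eqref{tilt}, the left side of~\eqref{end-system} differs from $\Ll_b$ by a map that vanishes at $0$ and has Lipschitz constant $O(\kappa+b^{1/2})$ on the ball of radius $2C_1\kappa$. By the contraction mapping theorem, \eqref{end-system} has exactly one solution in that ball, and the solution is within $O(\kappa^2+\kappa b^{1/2})$ of $\Ll_b^{-1}(0,f)$.

Let $\Gamma(b,f)$ be the $Y$-graph of $v=v_\tau+\xi$, dilated by $b$ and translated vertically by $c+b\,g(1/b)$. Then~\eqref{end-1} holds, and~\eqref{end-2} follows from~\eqref{tilt} and the last assertion of Theorem~\ref{linear-theorem}. Uniqueness and the Arzel\`a--Ascoli Theorem give~\eqref{end-3}.
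\end{proof}

\section{Minimal Hypersurfaces with Many Ends}\label{many-ends-section}

From now on $N$ is fixed and $s>0$ is a small parameter, which will be the spacing between the necks. Unless we say otherwise, the constants $c>0$ and $C<\infty$ are independent of $s$.

\begin{theorem}\label{many-ends-theorem}
For all small $s$ there is a flat manifold $X$, with $\iota$ proper, whose boundary $\Sigma$ is a connected minimal hypersurface. There are also numbers $R=R(s)$, tending to $\infty$ as $s\to0$, such that the following hold.
\begin{enumerate}[\upshape(1)]
\item\label{many-1} $X$ is the union of a compact piece $X_0$ and finitely many disjoint unbounded pieces $X_1,\dots,X_k$, on each of which $\iota$ is injective. Each $X_i$ meets $X_0$ in a flat $m$-disk $\Delta_i$, called a {\bf waist}.
\item\label{many-2} For each $\delta>0$, we have $RD_{-\delta}\subset\iota(X_0)\subset RD_\delta$ if $s$ is small enough.
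\item\label{many-3} Given a sequence $s\to0$ and a waist for each $s$, a subsequence of the manifolds $X$, based at those waists, converges smoothly after rigid motions to $aK$ for some $a\in[c,C]$. The waists converge to $aK\cap\{h=0\}$.
\item\label{many-4} On $\Sigma$ we have $|A|\le1/100$ and $|\nabla A|\le C$. If $d$ is the distance in $X$ to $\Sigma$, then the normal exponential map identifies $\Sigma\times[0,4]$ with $\{d\le4\}$.
\item\label{many-5} The intrinsic diameter of $\Sigma\cap X_0$ is at most $CR$. For $i\ge1$, we have $|A|\le C/\dist(\cdot,\Delta_i)$ on $\Sigma\cap X_i$, and outside a compact set $\Sigma\cap X_i$ is a graph with bounded slope.
\end{enumerate}
\end{theorem}

We will identify $X_0$ with $\iota(X_0)$.

For a small function $w$ on $N$, let $N_w$ be the normal graph of $w$, let $dA_w$ be its area element, and let $\Hh(w)$ be its mean curvature, regarded as a function on $N$. Fix a constant $\mu>\max_N|A|^2$, and set
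\[
   \Pp(w)=\Hh(w)-H+\mu w,\qquad\text{where $H=\Hh(0)$}.
\]

\begin{lemma}\label{outer-lemma}
Suppose that $e_j\in C^{0,\theta}(N)$ are uniformly bounded in $L^\infty$ and converge weakly to $0$. Then for large $j$, the equation $\Pp(w)=e_j$ has a unique solution $w_j=\Pp^{-1}e_j$ in a fixed neighborhood of $0$ in $C^{1,\theta}(N)$. It depends continuously on $e_j\in L^\infty$, and
\[
   \|w_j\|_{C^{1,\theta}}\to0,\qquad \|w_j\|_{C^{2,\theta}}\le C(1+\|e_j\|_{C^{0,\theta}}).
\]
\end{lemma}

\begin{proof}
Let $C^{-1,\theta}$ be the space of distributions $\Div V+f$ with $V$ and $f$ in $C^{0,\theta}$. Since $\Hh(w)$ is the divergence of a smooth function of $(p,w,\nabla w)$ plus another such function, $\Pp$ is a smooth map from a neighborhood of $0$ in $C^{1,\theta}$ to $C^{-1,\theta}$. Its derivative at $0$ is $-\Delta+\mu-|A|^2$, which is an isomorphism. The inclusion of $L^\infty$ in $C^{-1,\theta}$ is compact, so $e_j\to0$ in $C^{-1,\theta}$. The inverse function theorem now gives everything but the last inequality. That inequality is the Schauder estimate, since the coefficients of the equation are bounded in $C^{0,\theta}$.
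\end{proof}

\begin{proof}[Proof of Theorem~\ref{many-ends-theorem}]
Choose a maximal set of points $p_1,\dots,p_k$ in $N$ at mutual intrinsic distances at least $10s$. Their Voronoi cells $V_i$ have diameter at most $20s$ and contain the balls of radius $5s$ about the $p_i$. Let
\[
   \Kk=\{w\in C^{2,\theta}(N):\ \|w\|_{C^1}\le\delta_0,\ \ \|w\|_{C^{2,\theta}}\le s^{-2\theta}\},
\]
where $\delta_0$ is so small that $N_w$ is embedded and $H-\mu w\ge c$ for $w\in\Kk$. This is a compact convex subset of $C^2(N)$. All estimates below are uniform in $w\in\Kk$ and in $i$.

Let $w\in\Kk$. Near the point $p_i+w(p_i)\nu(p_i)$, write $N_w$ as a graph over its tangent plane at that point, with $\ee_n$ as the outward normal, and dilate by $1/s$. This gives a function $k_i$ on the unit ball of $\RR^m$ with
\[
   \|k_i\|_{C^{2,\theta}}\le\kappa:=Cs^{1-2\theta}.
\]
Let $f_i$ be the restriction of $k_i$ to $\Sph^{m-1}$, and define $b_i>0$ by
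\begin{equation}\label{neck-size}
   |\Sph^{m-1}|\,(sb_i)^{m-1}=\int_{V_i}(H-\mu w)\,dA_w .
\end{equation}
(This is where the positivity of $H$ is used.) Then $cs\le b_i^{m-1}\le Cs$. By our choice of $\theta$,
\[
   \kappa^2+\kappa b_i^{1/2}+b_i^{2m-2}=o(s).
\]

Let $\ell_i$ be the function given by Proposition~\ref{end-proposition} for $\Gamma_i=\Gamma(b_i,f_i)$. Fix a smooth radial function $\chi$ that is $0$ for $r\le0.6$ and $1$ for $r\ge0.8$, and define
\[
   \tilde k_i=\chi\,\ell_i+(1-\chi)\hat f_i
\]
on the unit ball. Then $\tilde k_i=\hat f_i+b_i^{m-1}\chi G+o(s)$ in $C^{2,\theta}$. Hence the mean curvature $\tilde H_i(y)$ of the graph of $\tilde k_i$ vanishes for $r\ge0.8$ and satisfies
\begin{equation}\label{capped-curvature}
   \tilde H_i=-b_i^{m-1}\Delta(\chi G)+o(s)\quad\text{in $C^{0,\theta}$}.
\end{equation}
Define a function $F(w)$ on $N$ as follows. At the point of $V_i$ that corresponds to $(y,k_i(y))$, it is $s^{-1}\tilde H_i(y)$. At all other points it is $0$. Let
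\[
   e(w)=F(w)-H+\mu w .
\]
By~\eqref{capped-curvature}, $\|e(w)\|_{L^\infty}\le C$ and $\|e(w)\|_{C^{0,\theta}}\le Cs^{-\theta}$. The integral of $-\Delta(\chi G)$ over the unit ball is $|\Sph^{m-1}|$, so~\eqref{neck-size} and~\eqref{capped-curvature} give
\[
   \int_{V_i}e(w)\,dA_w=o(s^m).
\]
The density $dA_w/dA_0$ has oscillation $O(\kappa)$ on $V_i$, so the same holds with $dA_0$ in place of $dA_w$. Thus $e(w)\to0$ weakly as $s\to0$.

By Lemma~\ref{outer-lemma}, $w\mapsto\Pp^{-1}e(w)$ maps $\Kk$ to itself if $s$ is small. It is continuous into $C^{1,\theta}$ by Proposition~\ref{end-proposition}\eqref{end-3}, and hence into $C^2$, since $\Kk$ is compact. By Schauder's theorem it has a fixed point $w$. Note that $w\to0$ in $C^1$ as $s\to0$, and that
\[
   \Hh(w)=F(w).
\]
Thus $N_w$ is minimal away from the graphs of the $k_i$. Furthermore, the graphs of $k_i$ and $\tilde k_i$ have the same boundary and the same mean curvature as a function of $y$. By the maximum principle $k_i=\tilde k_i$, so $k_i=\ell_i$ for $0.8\le r\le1$. Consequently, if we replace the graph of each $k_i$ by $\Gamma_i$ (and undo the dilation), we obtain a smooth, complete, connected minimal hypersurface.

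By Proposition~\ref{end-proposition}\eqref{end-1}, the horizontal plane through the center of the $i$th neck cuts that neck in a nearly round sphere. Let $\Delta_i$ be the flat disk bounded by the sphere. The part of $\Gamma_i$ between the sphere and $\partial\Gamma_i$, together with $\Delta_i$, is an embedded disk in the cylinder $\{r\le1,\ |h|\le o(1)\}$. These disks and the rest of $N_w$ bound a compact region $X_0\subset\RR^n$, which tends to $\overline D$ as $s\to0$. The other part of $\Gamma_i$, together with $\Delta_i$, is also embedded; let $X_i$ be the closed region above it. Let $X$ be the abstract union of $X_0$ and the $X_i$, glued along the $\Delta_i$.

The neck radii $a_i=sb_i$ are comparable to each other and to $s^{m/(m-1)}$. Dilate everything by
\[
   R=\Lambda/\min_i a_i,
\]
where $\Lambda$ is a constant. Assertions~\eqref{many-1}, \eqref{many-2}, \eqref{many-3} and~\eqref{many-5} follow from the construction and Proposition~\ref{end-proposition}\eqref{end-1}, since $\kappa\to0$. Before dilation, the curvature of $N_w$ is $O(s^{-2\theta})=o(R)$. Thus as $s\to0$, every limit of $X$ based at points of $\Sigma$ is either a halfspace or a solid catenoid with waist radius at least $\Lambda$, and the convergence is smooth by elliptic regularity. This gives~\eqref{many-4}, provided we fix $\Lambda$ sufficiently large.
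\end{proof}

\section{Barriers}\label{barriers-section}

Let $X$ be as in Theorem~\ref{many-ends-theorem}, and let $L=\Delta+|A|^2$ be the Jacobi operator of $\Sigma$. We begin by recording the instability of the necks.

On $\Cc$, the Jacobi field
\[
   J=\langle x,\nu\rangle=\frac{rg'-g}{\sqrt{1+g'^2}}
\]
is positive for $r<r_0$ and negative for $r>r_0$, for a certain $r_0>1$, and it is bounded away from $0$ at infinity. Fix $c_0>0$ so small that $\{J+c_0\ge0\}$ is compact. The Jacobi operator of $\Cc$ maps $J+c_0$ to $c_0|A|^2>0$. Now transplant $J+c_0$ to any one of the necks of $\Sigma$, using Proposition~\ref{end-proposition}\eqref{end-1}. For small $s$ we obtain a function $\zeta$, defined near that neck, such that $\{\zeta\ge0\}$ is compact, lies within distance $C$ of the waist, and satisfies
\begin{equation}\label{zeta}
   \|\zeta\|_{C^2}\le C,\qquad L\zeta\ge c\qquad\text{on $\{\zeta\ge0\}$}.
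\end{equation}

\begin{lemma}\label{eigenfunction-lemma}
There are a number $\lambda\in[c,10^{-4}]$ and a function $\varphi:\Sigma\to(0,1]$ such that
\[
   L\varphi=\lambda\varphi,\qquad |\nabla\varphi|+|\nabla^2\varphi|\le C\varphi ,
\]
and such that $\varphi\ge e^{-CR}$ on the set $\{\zeta\ge0\}$ of each neck.
\end{lemma}

\begin{proof}
Let $\lambda$ be the top of the $L^2$ spectrum of $L$. Then $\lambda\le\sup|A|^2\le10^{-4}$, and the test function $\max(\zeta,0)$ shows that $\lambda\ge c$. Since $|A|\to0$ at infinity, $\lambda$ is an eigenvalue with a positive eigenfunction $\varphi\in L^2$. The derivative bounds follow from the Harnack inequality, the Schauder estimates, and Theorem~\ref{many-ends-theorem}\eqref{many-4}. In particular, $\varphi\to0$ at infinity. Normalize it so that $\max\varphi=1$. Where the maximum is attained, $|A|^2\ge\lambda\ge c$. By Theorem~\ref{many-ends-theorem}\eqref{many-5}, such a point is within intrinsic distance $CR$ of every neck. Since $|\nabla\log\varphi|\le C$, the lower bound follows.
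\end{proof}

We write points of the collar $\{d\le4\}$ as $(p,d)$ with $p\in\Sigma$, and we let $z=x_{n+1}$. If $w(p,z)$ is positive and small and $w_z>0$, then the region $\{d>w(p,z)\}$ is the region below the graph of a function $u(p,d)$. We call $w$ the {\bf profile} of $u$. Expanding $H-\langle\nu,\ee_{n+1}\rangle$ about the cylinder $\Sigma\times\RR$ gives
\begin{equation}\label{expansion}
   \Qq u=\Dd w+O(|w|_2^2),\qquad \Dd w:=Lw+w_{zz}-w_z ,
\end{equation}
wherever $|w|_2\le c$. Here $|w|_2$ is the sum of the norms of $w$ and of its first and second derivatives at the point in question. By Theorem~\ref{many-ends-theorem}\eqref{many-4}, the constants do not depend on $s$.

Let $\alpha$ be the smaller root of
\[
   \alpha^2-\alpha+\lambda=0 .
\]
Thus $c\le\alpha\le1/6$ and $\Dd(\varphi e^{\alpha z})=0$.

\begin{proposition}\label{barrier-proposition}
There are constants $\beta>0$ and $T<\infty$, independent of $s$, for which the following hold.
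\begin{enumerate}[\upshape(1)]
\item\label{barrier-1} The function
\[
   u^+=\frac1\alpha\log\frac{d}{\beta\varphi-d}
\]
is a supersolution on $\{0<d<\beta\varphi\}$. (We set $u^+=\infty$ on the rest of the interior of $X$.)
\item\label{barrier-2} There is a $C^{1,1}_{\rm loc}$ subsolution $u^-$ on the interior of $X$ such that $u^-\le\min(u^+,-T)$ everywhere and $u^-=-T$ on $\{d\ge\pi\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The profile of $u^+$ is $w^+=\beta\varphi\,\varsigma$, where $\varsigma=e^{\alpha z}/(1+e^{\alpha z})$. Since $\varsigma'=\alpha\varsigma(1-\varsigma)$,
\[
   \Dd w^+=\alpha\beta\varphi\,\varsigma^2(1-3\alpha+2\alpha\varsigma)\ge\tfrac12\alpha\beta\varphi\,\varsigma^2 .
\]
Also $|w^+|_2\le C\beta\varphi\,\varsigma$ and $\varphi\le1$. Hence~\eqref{barrier-1} follows from~\eqref{expansion} if $\beta$ is small.

To prove~\eqref{barrier-2}, first consider the function
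\[
   \psi=\begin{cases}-T+2\log\sin(d/2)&\text{if $0<d\le\pi$},\\ -T&\text{if $d\ge\pi$}.\end{cases}
\]
The level sets of $d$ in the collar have mean curvature $H_d\le2|A|^2d$. Thus for $d<\pi$,
\[
   \Qq\psi=-\tfrac12\sin(d/2)+H_d\cos(d/2)\le-\frac d{2\pi}+2|A|^2d<0 ,
\]
while $\Qq\psi=-1$ for $d>\pi$. So $\psi$ is a $C^{1,1}_{\rm loc}$ subsolution. Its profile is
\[
   \sigma(z)=2\arcsin e^{(z+T)/2}\qquad(z\le-T).
\]
We need to modify $\psi$ near $\Sigma$ so that it lies below $u^+$. Let $\chi(z)$ be a cutoff function with bounded derivatives that is $1$ for $z\le-T-T_0-1$ and $0$ for $z\ge-T-T_0$, and let
\[
   w^-=\sigma+\chi\,\beta\varphi\,(e^{\alpha z}+e^{2\alpha z})\qquad(z\le-T).
\]
If $T_0$ is large, then $\sigma$ is small and $\Dd\sigma\le-\sigma/5$ for $z\le-T-T_0$. Also
\[
   \Dd(\varphi e^{2\alpha z})=-\alpha(1-3\alpha)\varphi e^{2\alpha z}.
\]
Thus where $\chi=1$, the right side of~\eqref{expansion} is at most
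\[
   -\tfrac15\sigma-\tfrac12\alpha\beta\varphi e^{2\alpha z}+C\sigma^2+C\beta^2\varphi^2e^{2\alpha z},
\]
which is negative if $\beta$ is small and $T_0$ is large. Fix such $\beta$ and $T_0$. On the interval $-T-T_0-1\le z\le-T-T_0$, the functions $\sigma$ and $\sigma'$ are bounded below independently of $T$, whereas $|w^--\sigma|_2\le Ce^{-\alpha T}$. So if $T$ is large, then $w^-_z>0$ and the right side of~\eqref{expansion} is negative on that interval as well.

Therefore $w^-$ is the profile of a subsolution $u^-$ that agrees with $\psi$ for $d\ge\sigma(-T-T_0)$. We extend $u^-$ by $-T$ to $\{d\ge\pi\}$. Finally, $w^+\le\beta\varphi e^{\alpha z}$. This is at most $w^-$ where $\chi=1$, and for large $T$ it is at most $\sigma$ on $[-T-T_0-1,-T]$. Hence $u^-\le u^+$.
\end{proof}

\section{Closing the Necks}\label{closing-section}

A translator over $RD$ with boundary values $0$ has height of order $R^2$. In this section we show that any translator below $u^+$ closes all of the necks by height $O(R)$.

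For $\rho$ so large that $\{|\iota|<\rho\}$ contains the $R$-neighborhood of $X_0$, let $X^\rho$ be the set of interior points of $X$ at which $|\iota|<\rho$.

\begin{proposition}\label{closing-proposition}
If $s$ is small and if $u$ is a translator on $X^\rho$ with $u\le u^+$, then $u\le CR$ on the interior of each waist. The constant $C$ is independent of $s$, $\rho$ and $u$.
\end{proposition}

\begin{proof}
Fix a waist $\Delta_i$ and the corresponding function $\zeta$.

{\bf Step 1}: There is a constant $\beta'>0$ such that $u\le CR$ on the set
\[
   E=\{(p,d):0<d\le\beta'\zeta(p)/2\}.
\]
Let $\eta$ be the minimum of $\beta\varphi/2$ on $\{\zeta\ge0\}$. By Lemma~\ref{eigenfunction-lemma}, $\eta\ge e^{-CR}$. Over $\{\zeta\ge0\}$ we have
\begin{equation}\label{seed}
   u\le u^+\le0\qquad\text{for $0<d\le\eta$}.
\end{equation}
Now consider
\[
   v=\frac1{\alpha'}\log\frac d{\beta'\zeta-d}\qquad\text{on $\{0<d<\beta'\zeta\}$}.
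\]
Its profile is $w=\beta'\zeta\varsigma$, where now $\varsigma=e^{\alpha'z}/(1+e^{\alpha'z})$. By~\eqref{zeta},
\[
   \Dd w\ge\beta'\varsigma\,(c-C\alpha'),\qquad|w|_2\le C\beta'\varsigma .
\]
Thus $v$ is a supersolution if we fix $\alpha'$ and $\beta'$ sufficiently small. Apply the maximum principle to $u-v$ on $\{\eta<d<\beta'\zeta\}$. Where $d=\eta$, we have $u\le0$ and $v\ge-CR$. At the rest of the boundary, $v\to\infty$. Hence $u\le v+CR$ on that set. Since $v\le0$ on $E$, this and~\eqref{seed} prove the claim.

{\bf Step 2}: For small $s$, we have $\sup_{\Delta_i}u\le C+\sup_Eu$.

If not, then there is a sequence $s\to0$ and, after subtracting constants, a sequence of translators that are nonpositive on $E$ and whose suprema over $\Delta_i$ tend to $\infty$. By Theorem~\ref{many-ends-theorem}\eqref{many-3}, we can assume that the domains converge to $aK$. Let $Z\subset K$ be the blow-up set, dilated by $1/a$. It meets the plane $\{h=0\}$. Since $\zeta$ converges to $J+c_0$, which is positive for $r\le r_0$,
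\begin{equation}\label{band}
   \text{$Z$ is disjoint from a neighborhood of $\Cc\cap\{r\le r_0\}$.}
\end{equation}

We get a contradiction by pushing in smaller catenoids. For $0<t\le1$, let
\[
   O_t=\{(y,h):\ t\le r\le r_0,\ \ |h|\le t\,g(r/t)\}.
\]
This is a compact region whose boundary consists of a portion of $t\,\Cc$ and a portion of the cylinder $\{r=r_0\}$. By~\eqref{band}, $O_1$ is disjoint from $Z$. Hence so is $O_{t_0}$ for some $t_0<1$. Since $g(r)/r$ is strictly decreasing for $r\ge r_0$, we have
\[
   t\,g(r_0/t)\le t_0\,g(r_0/t_0)<g(r_0)\qquad\text{for $0<t\le t_0$}.
\]
So for $t\le t_0$, the cylindrical portion of $\partial O_t$ stays in a fixed compact set disjoint from $K$.

Now let $\Phi(y,h)=(y+y_0,(1+\epsilon)h)$, where $\epsilon>0$. Stretching $K$ vertically makes the mean curvature of its boundary positive. If $\epsilon$ and $|y_0|$ are small, then
\begin{enumerate}[\upshape(i)]
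\item $\Phi(O_{t_0})$ is disjoint from $Z$,
\item for $t\le t_0$, the cylindrical portion of $\partial\Phi(O_t)$ is disjoint from $K$, and
\item for $t\le t_0$, $\Phi(O_t)$ is disjoint from $Z\cap\Cc$, by~\eqref{band}.
\end{enumerate}
Suppose that $\Phi(O_t)$ meets $Z$ for some $t\in(0,t_0]$, and take the largest such $t$. Then $Z$ does not meet the interior of $\Phi(O_t)$. By (ii) and (iii), a point of contact lies in the interior of $K$ and on $\Phi(t\,\Cc)$, and near that point $Z$ is contained in $\Phi(tK)$. This contradicts Lemma~\ref{blow-up-lemma}.

Thus $Z$ is disjoint from all of the $\Phi(O_t)$, and therefore from the punctured disk $\{h=0,\ 0<|y-y_0|\le r_0\}$. Using two different values of $y_0$, we conclude that $Z$ does not meet $\{h=0\}$. This contradiction completes Step 2, and with it the proof.
\end{proof}

\section{The Approximation Theorem}

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
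Fix a small $s$. Let $B:\RR^n\to\RR$ be the bowl soliton. For each large $\rho$, choose a constant $C_\rho$ so that $B\circ\iota+C_\rho\ge0$ on $X^\rho$. By Theorem~\ref{perron-theorem} and Proposition~\ref{barrier-proposition}, there is a translator $u_\rho$ on $X^\rho$ with
\[
   u^-\le u_\rho\le\min(u^+,\ B\circ\iota+C_\rho).
\]

Let $\delta>0$ be small, and let $v^\pm$ be the translators on $RD_{\pm\delta}$ with boundary values $0$. If $s$ is small enough, then by Theorem~\ref{many-ends-theorem}\eqref{many-2}, $X_0\subset RD_\delta$ and $d\ge\pi$ on $RD_{-\delta}$. Thus $u_\rho\ge-T$ on $RD_{-\delta}$. On the other hand, $\partial X_0$ consists of a portion of $\Sigma$, along which $u_\rho\to-\infty$, and of the waists, on which $u_\rho\le CR$ by Proposition~\ref{closing-proposition}. By the maximum principle,
\begin{equation}\label{trapped}
   u_\rho\ge v^--T\ \ \text{on $RD_{-\delta}$},\qquad u_\rho\le v^++CR\ \ \text{on the interior of $X_0$}.
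\end{equation}

Let $\rho\to\infty$. By Theorem~\ref{compactness-theorem}, a subsequence of the $u_\rho$ converges to a continuous function $u$ from the interior of $X$ to $(-\infty,\infty]$. It satisfies~\eqref{trapped} and $u\le u^+$. Let $\Omega$ be the component of $\{u<\infty\}$ that contains the interior of $X_0$, and let $M\subset X\times\RR$ be the graph of $u|_\Omega$. The function $u$ tends to $-\infty$ at the points of $\partial\Omega$ in $\Sigma$, and to $+\infty$ at the other points of $\partial\Omega$. Thus $M$ is a closed subset of $X\times\RR$. Since $\iota$ is proper, $\iota\times\mathrm{id}$ is a proper immersion of $M$ into $\RR^{n+1}$. In particular, $M$ is a complete translator. Its mean curvature $(1+|Du|^2)^{-1/2}$ is positive.

Next we bound the area. Extend the upward unit normal of $M$ to $\Omega\times\RR$ by vertical translation. By~\eqref{translator-equation}, the resulting unit vector field has positive divergence. Let $W\subset\subset\Omega\times\RR$ be a region with piecewise smooth boundary. Applying the divergence theorem to the part of $W$ above $M$ gives the familiar one-sided bound
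\begin{equation}\label{one-sided}
   \area(M\cap W)\le\area(\partial W\cap\{z\ge u\}).
\end{equation}
The same argument applies when $W$ is the preimage in $(\Omega\cap\{d>\epsilon\})\times\RR$ of a ball of radius $t$ in $\RR^{n+1}$, because the part of $W$ above $M$ is still relatively compact in $\Omega\times\RR$. Now $\iota$ is at most $(k+1)$-to-one, and $\Sigma$ has bounded area ratios by Theorem~\ref{many-ends-theorem}\eqref{many-5} and the monotonicity formula. Letting $\epsilon\to0$, we find that the area of $M$ in any ball of radius $t$ is at most $C(s)\,t^n$. Hence $M$ has finite entropy.

Now take any sequence $s_j\to0$, and let $M_j$, $R_j$ and $u_j$ be the corresponding $M$, $R$, and restriction of $u$ to the interior of $X_0$. We have proved~\eqref{main-1}. Divide~\eqref{trapped} by $R_j^2$. Since $T$ and $C$ are independent of $s$, Assertion~\eqref{main-2} follows from Theorem~\ref{regularization-theorem} and~\eqref{parallel-domains}, by letting first $j\to\infty$ and then $\delta\to0$.

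To prove~\eqref{main-3}, we argue as in the theory of elliptic regularization. The graphs
\[
   S_j(t)=\{(x,z):z=R_j(U_j(x)-t)\}
\]
form a smooth mean curvature flow. Work in a bounded open subset of $D\times\RR$ over which $U$ is smooth and $DU\ne0$. By~\eqref{main-2}, any thin tubular neighborhood of $S(t)=\{U=t\}\times\RR$ contains $S_j(t)$ for large $j$, and one of its two faces lies below $S_j(t)$. By~\eqref{one-sided}, every limit of the area measures of the $S_j(t)$ is therefore at most the area measure of $S(t)$. It follows that the localized Gaussian density ratios of these flows at small scales are as close to $1$ as we like when $j$ is large. By White's local regularity theorem~\cite{W1}, $S_j(t)\to S(t)$ smoothly and with multiplicity one. Intersecting with the plane $\{z=0\}$, which is transverse to $S(t)$, gives~\eqref{main-3}.

Finally, fix a small $\delta>0$. Each $X_i$ retracts onto the disk $\Delta_i$, and $X_0$ lies in $RD_\delta$, which retracts onto the closure of $RD_{-\delta}$. Hence $X$, and with it $\Omega$, retracts onto the closure of $RD_{-\delta}$. This proves~\eqref{main-4}.
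\end{proof}

\begin{proof}[Proof of Corollaries~\ref{slice-corollary} and~\ref{topology-corollary}]
A closed hypersurface with $H\ge0$ flows immediately to hypersurfaces with $H>0$, so in Corollary~\ref{slice-corollary} we may assume that $H>0$. For small $t>0$, the function $U$ is smooth with $DU\ne0$ near $\{U=t\}$, and $\{U=t\}\to N$ smoothly as $t\to0$. By Theorem~\ref{main-theorem}\eqref{main-3}, the slice of $M_j$ at height $R_j^2t$ has a component that converges smoothly to $\{U=t\}$ after dilation by $1/R_j$. A diagonal argument gives Corollary~\ref{slice-corollary}.

For Corollary~\ref{topology-corollary}, let $D$ be a thin tubular neighborhood of the submanifold. Its boundary is connected and has positive mean curvature, and $\overline D$ retracts onto the submanifold. Now apply Theorem~\ref{main-theorem}\eqref{main-4}.
\end{proof}

\section{Appendix: The Jacobi Operator of the Catenoid}

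We use the notation and the norms of Section~\ref{ends-section}. For the Fredholm theory on cylinders used here, see~\cite{LM}; for similar statements about catenoids, see~\cite{FP}.

\begin{lemma}\label{catenoid-lemma}
On the whole catenoid, $\Ll$ is an isomorphism from $\{\|\xi\|_{2,\varpi}<\infty\}$ to $\{\|F\|_{0,\varpi}<\infty\}$.
\end{lemma}

\begin{proof}
We have $\Ll\xi=-r^2(\Delta+|A|^2)(\langle Y,\nu\rangle\xi)$, so it suffices to treat $r^2(\Delta+|A|^2)$. Use the product coordinates $(t,\omega)\in\RR\times\Sph^{m-1}$, with $t\to+\infty$ on the upper end; then $r$ is comparable to $e^{|t|}$. Conjugating by $r^{(m-2)/2}$ turns the operator into
\[
   \partial_t^2+\Delta_\omega-\left(\frac{m-2}2\right)^2+V(t),
\]
where $V$ decays exponentially, and it turns $\varpi$ into a weight comparable to $e^{-(m+1)t/2}$. The indicial roots are $\pm(l+(m-2)/2)$ for $l=0,1,2,\dots$, and $(m+1)/2$ is not among them. Hence the operator without $V$ is an isomorphism. Multiplication by $V$ is compact, so our operator is Fredholm of index zero.

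It remains to prove injectivity, which we do for each degree $l$ of spherical harmonics. If $l\le1$, then no nonzero Jacobi field is $O(r^{1/2-m})$ on the upper end, since the fastest possible decay is $r^{2-m-l}$. If $l\ge2$, then a Jacobi field that is $O(\varpi)$ is $O(r^{2-m-l})$ on both ends. Horizontal translations give the positive solution $r^{1-m}$ of the radial equation for $l=1$. The quotient by $r^{1-m}$ of the radial part of our Jacobi field tends to $0$ at both ends. It can have no positive maximum or negative minimum, because $l>1$. Hence it vanishes.
\end{proof}

\begin{theorem}\label{linear-theorem}
For small $b$, the map $\Ll_b$ in~\eqref{linear-map} is an isomorphism, and the norm of its inverse is bounded independently of $b$. If $\Ll_b(\xi,\tau,c)=(0,f)$, then
\[
   \|c+\tau\cdot y+b\,\xi(y/b)-\hat f\|_{C^{2,\theta}(\mathcal A)}\le Cb^{1/2}\|f\|_{C^{2,\theta}} .
\]
\end{theorem}

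\begin{proof}
Suppose first that $\Ll_b(\xi,\tau,c)=0$. As in Lemma~\ref{catenoid-lemma}, the components of $\xi$ of degree $l\le1$ vanish, and hence so do $\tau$ and $c$. The components of degree $l\ge2$ vanish on $\partial\Cc_b$, so they vanish everywhere by the same maximum principle argument. Thus $\Ll_b$ is injective.

Now let $(F,f)$ have norm $1$. Extend $F$ to $\Cc$, increasing its norm by at most a constant factor, and solve $\Ll\xi_0=F$ by Lemma~\ref{catenoid-lemma}. Write
\[
   f(\omega)-b\,\xi_0(\omega/b)=c+\tau\cdot\omega+f_1(\omega),
\]
where $f_1$ involves only harmonics of degree at least $2$. Then $b^{-1/2}\|\xi_0\|_{2,\varpi}$, $|c|$, $|\tau|$ and $\|f_1\|_{C^{2,\theta}}$ are all bounded. Let
\[
   \xi_1=\chi\,b^{-1}\hat f_1(by),
\]
where $\chi$ is a fixed cutoff function that is supported in the part of the lower end where $r\ge2$ and is $1$ where $r\ge3$. Since $\hat f_1$ vanishes to second order at $0$, the function $\xi_1$ and its scale-invariant derivatives are $O(br^2)$. Thus $b^{-1/2}\|\xi_1\|_{2,\varpi}\le C$.

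On the lower end, $\Ll$ differs from $-r^2\Delta_y$ by an operator whose scale-invariant coefficients are $O(r^{-2})$. Since $\hat f_1$ is harmonic, $\Ll\xi_1=O(b)$, and so
\[
   b^{-1/2}\|\Ll\xi_1\|_{0,\varpi}\le Cb^{1/2}.
\]
Therefore $(F,f)\mapsto(\xi_0+\xi_1,\tau,c)$ is a uniformly bounded right inverse of $\Ll_b$, up to an error of norm $O(b^{1/2})$. A Neumann series gives a true inverse that differs from it by $O(b^{1/2})$. If $F=0$, then $\xi_0=0$ and $c+\tau\cdot y+b\,\xi_1(y/b)=\hat f$ on $\mathcal A$. This gives the last assertion.
\end{proof}

\end{document}
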